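# Balanced Calabi–Yau metrics, and the Fino–Vezzoni and Streets–Tian conjectures for threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Calabi–Yau theorem for balanced metrics in every dimension $n\ge3$. In particular, every balanced class on a non-Kähler Calabi–Yau manifold contains a Chern–Ricci flat metric. We also prove that a compact complex threefold is Kähler if it admits both a balanced and a pluriclosed metric, or if it is Hermitian-symplectic. This settles the Fino–Vezzoni and Streets–Tian conjectures in dimension three.

## 1. Results

Throughout, $X$ is a compact connected complex $n$-fold and $dd^c=i\partial\bar\partial$. A Hermitian metric $\omega$ is *balanced* if $d\omega^{n-1}=0$, *pluriclosed* if $dd^c\omega=0$, and *Hermitian-symplectic* if it is the $(1,1)$-part of a closed real form.

Fei [Fe] constructed non-Kähler Calabi–Yau manifolds and discussed two general conjectures, which he could check on his basic example. We prove the first in full and the second for all threefolds.

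### The balanced Gauduchon conjecture

This conjecture ([To, Conjecture 4.1], [FWW], [Fe, §1]) says that if $c_1^{BC}(X)=0$, then every balanced class contains a Chern–Ricci flat balanced metric. It was known in the following cases:

- on Kähler manifolds (Tosatti–Weinkove [TW], following Fu–Wang–Wu [FWW]);
- when there is an auxiliary metric $\alpha$ with $dd^c\alpha^{n-2}=0$ (Székelyhidi–Tosatti–Weinkove [STW]);
- under sign conditions on $dd^c\alpha^{n-2}$ (George [Ge], Huang [Hu]).

Giusti–Spotti [GiS] obtained further examples by gluing. We need no auxiliary hypothesis.

**Theorem A.** *Let $n\ge3$, let $\omega$ be a Hermitian metric, and let $\mu$ be a smooth volume form with $0<\mu<\omega^n$ everywhere. There are a smooth Hermitian metric $\tilde\omega$ and a smooth real $(n-2,n-2)$-form $\varphi$, arbitrarily small in $C^1$, such that*
$$\tilde\omega^{n-1}=\omega^{n-1}+dd^c\varphi,\qquad \tilde\omega^n=\mu .$$

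If $\omega$ is balanced, so is $\tilde\omega$. Any volume form can be scaled to lie below $\omega^n$ without changing its Ricci form. This gives the conjecture.

**Corollary.** *For $n\ge3$, every form in $c_1^{BC}(X)$ is the Chern–Ricci form of a balanced metric in any given balanced Bott–Chern class. If $\Omega$ is a holomorphic volume form, every balanced class contains a metric with $\|\Omega\|$ constant, hence with Chern and Bismut holonomy in $SU(n)$.*

This applies to the conifold transitions of Fu–Li–Yau [FLY], including $\#_k(S^3\times S^3)$ for $k\ge2$.

Some restriction on $\mu$ is necessary in Theorem A. If $\omega$ is Kähler, then $\int\tilde\omega^{n-1}\wedge\omega=\int\omega^n$, so the AM–GM inequality excludes every $\mu\ge\omega^n$ other than $\omega^n$ itself.

### The Fino–Vezzoni and Streets–Tian conjectures

The Fino–Vezzoni conjecture [FV], called a folklore conjecture in [Fe], says that a manifold with a balanced metric and a possibly different pluriclosed metric is Kähler. The Streets–Tian conjecture [ST, Question 1.7] says that Hermitian-symplectic manifolds are Kähler.

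For $n\ge3$ both were known only in special classes. These include Fujiki's class $\mathcal C$ [Ch1], twistor spaces [Ve], and homogeneous quotients [Kw, CC]. The first was also known for manifolds with balanced metrics of parallel Bismut torsion [CZ].

For a $(1,0)$-form $\gamma$ put $\mathfrak d\gamma=\bar\partial\gamma+\partial\bar\gamma$. For a pluriclosed metric $\omega_0$, let
$$\mathcal A=\{\omega_0+\mathfrak d\gamma>0\}$$
be the convex set of smooth metrics in its Aeppli class. Note that $dd^cu=\mathfrak d(-\frac i2\partial u)$.

**Theorem B.** *For a compact complex threefold $X$ the following are equivalent.*

1. *$X$ is Kähler.*
2. *$X$ admits a balanced metric and a pluriclosed metric.*
3. *$X$ admits a Hermitian-symplectic metric.*
4. *$X$ admits a pluriclosed metric $\omega_0$ with $\sup_{\omega\in\mathcal A}\int\omega\wedge\omega_0^2<\infty$.*

On a $\partial\bar\partial$-manifold every pluriclosed metric is Hermitian-symplectic. Hence every pluriclosed $\partial\bar\partial$-threefold is Kähler. We do not prove Theorem B for $n\ge4$; the dimension enters essentially in identity (10).

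### Methods

The two proofs are independent. Theorem A uses corrugations in the spirit of Nash [Na]. Concavity of $\log\det$ then gives the linearized equation a maximum principle, which allows an exact smooth correction.

Theorem B maximizes volume in an Aeppli class, a strategy proposed by Dinew–Popovici [DiP] in the Hermitian-symplectic case. We improve a maximizing sequence by running the pluriclosed flow for very short times. We then extract a Kähler current, using the Monge–Ampère duality method of Chiose [Ch2] and Popovici [Po] together with a second variation argument.

## 2. Proof of Theorem A

Every positive $(n-1,n-1)$-form is $\Psi=\omega^{n-1}/(n-1)!$ for a unique metric $\omega$. In an $\omega$-unitary coframe, real $(n-1,n-1)$-forms are Hermitian matrices, with $\Psi$ the identity. Moreover $\det\tilde\Psi/\det\Psi=(\tilde\omega^n/\omega^n)^{n-1}$.

**Lemma 1.** *There is $c_n>0$, depending only on $n\ge3$, with the following property. Let $\Psi>0$, and let $h>0$ be smooth with $(\max h)^{5/2}\le c_n(\min h)^2$. Then there is a smooth real $\varphi$, arbitrarily $C^1$-small, with*
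$$\Psi+dd^c\varphi>0,\qquad \det(\Psi+dd^c\varphi)=e^{-h}\det\Psi .$$

To deduce Theorem A, put $h=(n-1)\log(\omega^n/\mu)$. For large $k$ the function $h/k$ satisfies the hypothesis. Since $c_n$ does not depend on $\Psi$, we can apply the lemma $k$ times.

*Proof.* Put $a^2=\max h$ and $m=\min h$. Then $a^5\le c_nm^2$, which implies $a\le c_n$ and $a^3\le c_nm$.

Let $N$ be large. Write $\|\cdot\|_k$ for the $C^{k,1/2}$ norm of $\omega$, with each derivative weighted by $N^{-1}$ and the Hölder seminorm by a further $N^{-1/2}$. For a fixed smooth tensor this tends to the sup norm as $N\to\infty$. Consequently all constants $C$ below depend only on $n$, once $N$ is large in terms of the data.

**Step 1: phases.** Near any point choose a real function $\theta$ with $1\le|\partial\theta|\le2$, and a unitary coframe with $e^1=\partial\theta/|\partial\theta|$. With $\omega_l=ie^l\wedge\bar e^l$, set
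$$\pi=|\partial\theta|^{-2}(\omega_2-\omega_3)\wedge\omega_4\wedge\dots\wedge\omega_n .$$
Then $i\partial\theta\wedge\bar\partial\theta\wedge\pi$ has eigenvalues $1,-1,0,\dots,0$.

Using a fine triangulation, refine this cover into $2n+1$ finite families of pairwise disjoint open sets. Let $U_0,\dots,U_{2n}$ be the unions of the families. After rescaling, we have $\theta_j,\pi_j$ on $U_j$ such that
$$4^j\le|\partial\theta_j|\le2\cdot4^j,\qquad |\pi_j|\le C,$$
and $P_j=i\partial\theta_j\wedge\bar\partial\theta_j\wedge\pi_j$ satisfies $\operatorname{tr}P_j=0$ and $\operatorname{tr}P_j^2=2$.

Choose $b_j\in C_c^\infty(U_j)$ with $\sum b_j^2=2h$, and put $M=\sum b_j\cos(N\theta_j)P_j$. Then
$$\operatorname{tr}M=0,\qquad \tfrac12\operatorname{tr}M^2=h+\sum_\ell q_\ell\cos(N\psi_\ell).$$
Each $\psi_\ell$ is either $\theta_j+\theta_k$, or $\theta_j-\theta_k$ with $j\ne k$. Thus $1\le|\partial\psi_\ell|\le C$. The $q_\ell$ are independent of $N$, compactly supported in the domain of $\psi_\ell$, and bounded by $Ca^2$.

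**Step 2: an approximate solution.** The form $i\partial\psi\wedge\bar\partial\psi\wedge\omega^{n-2}$ is semipositive with trace $(n-1)!\,|\partial\psi|^2$. Define
$$\varphi_0=-N^{-2}\Big(\sum_j b_j\cos(N\theta_j)\pi_j+\sum_\ell \frac{q_\ell\cos(N\psi_\ell)}{(n-1)!\,|\partial\psi_\ell|^2}\,\omega^{n-2}\Big).$$
Then $\|N^2\varphi_0\|_2\le Ca$. In the norm $\|\cdot\|_0$ we have $dd^c\varphi_0=M+M'+o(1)$ as $N\to\infty$, where
$$\|M'\|_0\le Ca^2,\qquad \operatorname{tr}M'=\sum q_\ell\cos(N\psi_\ell).$$
Put $\Psi_1=\Psi+dd^c\varphi_0$. Taylor expansion of $\log\det$ gives
$$\|\Psi_1-\Psi\|_0\le Ca,\qquad \log\frac{\det\Psi_1}{\det\Psi}=-h+e,\qquad\|e\|_0\le Ca^3. \tag{1}$$

**Step 3: the linearization.** Set
$$\chi=K\omega^{n-2}+a^{-1}N^2\varphi_0,\qquad \mathcal Pu=N^{-2}dd^c(u\chi),\qquad \mathcal Lu=\operatorname{tr}(\Psi_1^{-1}\mathcal Pu).$$
Then $\|\mathcal Pu\|_0\le C\|u\|_2$. For $K=K(n)$ large, $\mathcal L$ is a scalar elliptic operator. On balls of radius $1/N$ rescaled to unit size, its ellipticity and the Hölder norms of its coefficients are controlled by $n$ alone.

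By concavity of $\log\det$ and (1), its zeroth-order coefficient satisfies
$$\mathcal L1=\frac1a\operatorname{tr}\big(\Psi_1^{-1}(\Psi_1-\Psi)\big)+o(1)\le\frac{-h+e}{a}+o(1)\le-\frac m{2a}.$$
By the maximum principle, $\mathcal L$ is invertible and $\sup|u|\le(2a/m)\sup|\mathcal Lu|$. Since $a/m\ge1$, the Schauder estimates on the rescaled balls give
$$\|u\|_2\le C\frac am\|\mathcal Lu\|_0 .$$

**Step 4: correction.** The equation $\det(\Psi_1+\mathcal Pu)=e^{-h}\det\Psi$ has the form
$$u=-\mathcal L^{-1}(e+\mathcal R(u)).$$
Here $\mathcal R(0)=0$, and for small $u,v$,
$$\|\mathcal R(u)-\mathcal R(v)\|_0\le C(\|u\|_2+\|v\|_2)\|u-v\|_2 .$$
On the ball of radius $2\|\mathcal L^{-1}e\|_2\le Ca^4/m$, the right side of the fixed point equation has Lipschitz constant at most $Ca^5/m^2\le Cc_n$. For small $c_n$ it is therefore a contraction of this ball.

The fixed point has $\Psi_1+\mathcal Pu>0$ and is smooth by elliptic regularity. Take $\varphi=\varphi_0+N^{-2}u\chi$, whose $C^1$ norm is $O(1/N)$. ∎

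## 3. Theorem B: preliminaries

From now on $n=3$. Condition 1 clearly implies 2 and 3.

Condition 2 implies 4, because $\int\omega\wedge\omega_b^2$ is constant on $\mathcal A$ when $\omega_b$ is balanced.

Assume 3, and let $\Omega_0$ be a closed real form with $(1,1)$-part $\omega_0$. Then $\omega_0$ is pluriclosed. For $\omega=\omega_0+\mathfrak d\gamma\in\mathcal A$ write $\Omega_0+d(\gamma+\bar\gamma)=\omega+\beta+\bar\beta$, with $\beta$ of type $(2,0)$. Then
$$\int\Omega_0^3=\int\omega^3+6\int\beta\wedge\bar\beta\wedge\omega\ge\int\omega^3 .$$
Applying this to $(\omega+\omega_0)/2$ gives 4.

It remains to show that 4 implies 1. **We assume 4 from now on.** We use the following known results.

**(F) Pluriclosed flow** ([ST], [GFS, §9.8.1]). The flow (3) below has a short-time solution from any pluriclosed metric, and it preserves pluriclosedness. Suppose that a solution on $[0,t_0)$ is uniformly bounded below by a Hermitian metric, and that the Aeppli class of $\omega(0)-t_0\operatorname{Ric}(\omega(0))$ contains a metric. Then the solution extends smoothly past $t_0$.

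**(MA) Monge–Ampère estimates** ([Che], [GL]). Let $\omega$ be Hermitian and $F(x,u)$ smooth. Consider solutions of $(\omega+dd^cu)^n=e^{F(x,u)}\omega^n$ with $\omega+dd^cu>0$ and values in a fixed compact interval. They satisfy $C^k$ bounds for every $k$, depending only on $\omega$, the interval and bounds for $F$ and its derivatives.

**(R) Regularization** ([BK]). The radius-$r$ convolutions of a bounded plurisubharmonic function, taken in two holomorphic charts, differ by $o(1)$ locally uniformly as $r\to0$.

**(K) Kähler currents.** If $X$ carries a closed $(1,1)$-current dominating a Hermitian metric, then $X$ is in Fujiki's class $\mathcal C$ [DP]. A manifold in class $\mathcal C$ with a pluriclosed metric is Kähler [Ch1].

We also use the minimax theorem. If $\mathcal K$ is compact convex, $\mathcal G$ is convex, and $\Lambda$ is affine in each variable and continuous on $\mathcal K$, then $\max_{\mathcal K}\inf_{\mathcal G}\Lambda=\inf_{\mathcal G}\max_{\mathcal K}\Lambda$.

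The main analytic step is the following.

**Proposition 2.** *The number $V=\sup_{\mathcal A}\int\omega^3$ is finite. For every smooth volume form $\mu>0$ of mass one there is a sequence $\omega_k\in\mathcal A$ such that:*

- *(a) $\omega_k^3\to V\mu$ in $L^1$;*
- *(b) for each $B$, $\int(\omega_k+dd^cu)^3\to V$, uniformly over smooth $u$ with $\operatorname{osc}u\le B$ and $\omega_k+dd^cu>0$.*

## 4. Proof of Proposition 2

Fix $\mu$, and let $\varrho=-dd^c\log\mu$ be its Ricci form. In this section functions are integrated against $\mu$, and constants $C,K$ depend only on $(X,\omega_0,\mu)$. For a metric $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$ put
$$f=\log(\omega^3/\mu),\qquad E(\omega)=\int f,\qquad \sigma=\operatorname{tr}_\omega\omega_0,\qquad \Delta=g^{j\bar k}\partial_j\partial_{\bar k}.$$
Pointwise norms are those of $\omega$.

By condition 4, AM–GM and Jensen's inequality, $E^*=\sup_{\mathcal A}E$ is finite. Define the *deficit* $\delta=E^*-E$, which is nonnegative on $\mathcal A$. For $A\ge0$ we have $\det(1-s+sA)\ge(1-s)^3(1+s\operatorname{tr}A)$. Hence
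$$0\le\delta\big((1-s)\omega+s\omega_0\big)\le\delta(\omega)-3\log(1-s)-\int\log(1+s\sigma) \tag{2}$$
for $\omega\in\mathcal A$ and $0<s<1$.

### 4.1 Identities along the flow

Let $\nabla$ be the $(1,0)$-part of the Chern connection, and put
$$T_{ij\bar k}=\partial_ig_{j\bar k}-\partial_jg_{i\bar k},\qquad \tau_i=g^{j\bar k}T_{ij\bar k}.$$
In a unitary frame let $S_{i\bar j}=\sum_kR_{k\bar ki\bar j}$ and $Q_{i\bar j}=\sum_{k,p}T_{ik\bar p}\overline{T_{jk\bar p}}$. The pluriclosed flow has two equivalent forms [ST]:
$$\partial_tg_{i\bar j}=-S_{i\bar j}+Q_{i\bar j}=\partial_i\partial_{\bar j}\log\det g-\partial_{\bar j}\tau_i-\partial_i\overline{\tau_j}. \tag{3}$$
Comparing their traces gives $|T|^2=-2\operatorname{Re}g^{i\bar j}\partial_{\bar j}\tau_i$.

Put $\xi=\tau-\partial f$. Direct differentiation gives $\partial_j(\mu g^{j\bar k})=\mu g^{p\bar k}\xi_p$. So for every $(1,0)$-form $\beta$ and function $u$,
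$$\int g^{j\bar k}\partial_{\bar k}\beta_j=-\int\langle\beta,\xi\rangle,\qquad \int\Delta u=-\int\langle\partial u,\xi\rangle. \tag{4}$$

Set
$$\zeta=\tfrac12(\tau+\xi),\qquad D=\int\big(|\xi|^2+\tfrac12|T|^2\big).$$
Then $\int(|\zeta|^2+|\partial f|^2)\le CD$. Equation (3) reads $\partial_t\omega=\mathfrak d(i\zeta)-\varrho$, so
$$\hat\omega(t)=\omega(t)+t\varrho$$
stays in the initial Aeppli class. By (4) and the trace identity, $2\operatorname{Re}\int\langle\tau,\xi\rangle=\int|T|^2$. Therefore
$$\frac d{dt}E(\omega(t))=2\operatorname{Re}\int\langle\zeta,\xi\rangle-\int\operatorname{tr}_\omega\varrho=D-\int\operatorname{tr}_\omega\varrho. \tag{5}$$

Write $\Box=\partial_t-\Delta$ and $P=\omega_0/(1+\sigma)$, so that $|P|\le1$. We need forms of the usual parabolic Schwarz lemma and gradient estimate (compare [GFS, Chapter 9]).

**Lemma 3.** *Along the flow,*
$$\Box\sigma\le K\sigma^2,\qquad \Box\log(1+\sigma)\le K\sigma-|\nabla P|^2 .$$
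*If $v$ is real and $\Box v=0$, then $\Box|\partial v|^2\le0$.*

*Proof.* Regard the identity $\iota$ as a holomorphic section of $\operatorname{Hom}((TX,\omega),(TX,\omega_0))$, so that $\sigma=|\iota|^2$. The Bochner formula gives
$$\Delta\sigma\ge|\nabla\iota|^2+\langle S,\omega_0\rangle-K\sigma^2,$$
while $\partial_t\sigma=\langle S-Q,\omega_0\rangle$. Since $Q\ge0$, we get $\Box\sigma\le K\sigma^2-|\nabla\iota|^2$.

Let $w=\log(1+\sigma)$. We have $\partial\sigma=\langle\nabla\iota,\iota\rangle$ and $(1+\sigma)\nabla_lP_{j\bar k}=\langle\nabla_l\iota_j-w_l\iota_j,\iota_k\rangle$. Thus
$$|\nabla P|^2\le\frac{|\nabla\iota-\partial w\otimes\iota|^2}{1+\sigma}\le\frac{|\nabla\iota|^2}{1+\sigma}-|\partial w|^2 .$$
As $\Box w=\Box\sigma/(1+\sigma)+|\partial w|^2$, the second inequality follows.

For the last statement, use the following identities in a unitary frame, with repeated indices summed:
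$$\nabla_k\nabla_{\bar k}v_i=(\Delta v)_i+T_{ik\bar p}v_{p\bar k},\qquad \nabla_{\bar k}\nabla_kv_i=\nabla_k\nabla_{\bar k}v_i+S_{i\bar p}v_p .$$
With (3), the $S$ terms cancel and $Q$ completes a square:
$$\Box|\partial v|^2=-|\nabla\partial v|^2-\sum_{k,p}\big|v_{k\bar p}+T_{ik\bar p}v_{\bar i}\big|^2\le0. \qquad∎$$

### 4.2 Short-time bounds

**Lemma 4.** *There is $c>0$ such that the following holds for all small $\varepsilon$. If $\omega(0)\in\mathcal A$, $\omega(0)\ge\varepsilon\omega_0$ and $\delta(\omega(0))\le4\varepsilon$, then the flow exists on $[0,c\varepsilon]$. On this interval,*
$$\sigma\le\frac6\varepsilon,\qquad |\hat\omega-\omega|\le \frac{Ct}\varepsilon\le\frac12,\qquad\int\sigma\le C,\qquad \delta(\hat\omega(t))+\int_0^tD\,dt'\le C\varepsilon .$$

*Proof.* Take $c\le1/(6K)$. Initially $\sigma\le3/\varepsilon$, so Lemma 3 and the maximum principle give $\sigma\le6/\varepsilon$. Since $\omega_0-t\varrho>0$ for small $t$, (F) gives existence. The second bound follows from $|\varrho|\le C\sigma$ when $c$ is small. In particular $\hat\omega(t)\in\mathcal A$.

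Let $\Sigma=\max_t\int\sigma$. We have $|E(\hat\omega)-E(\omega)|\le Ct\Sigma$, so (5) gives
$$\delta(\hat\omega(t))+\int_0^tD\,dt'\le4\varepsilon+Cc\varepsilon\Sigma .$$
Apply (2) to $\hat\omega(t)$ with $s=\varepsilon$. Since $\varepsilon\sigma\le6$, this gives $\varepsilon\int\sigma\le C(\delta(\hat\omega(t))+\varepsilon)$. Hence $\Sigma\le C+Cc\Sigma$, with $C$ independent of $c$. Decrease $c$ to conclude. ∎

### 4.3 Cutting off the degenerate region

**Lemma 5.** *For small $\varepsilon$ there are $\omega\in\mathcal A$ and a smooth $\eta:X\to[0,1]$ with $\delta(\omega)\le C\varepsilon$ and $\int\sigma\le C$, such that as $\varepsilon\to0$,*
$$\int(1-\eta)\to0,\qquad\int|\partial\eta|^2\to0,\qquad\varepsilon\sup_{\operatorname{supp}\eta}\big(\sigma+|\partial\eta|\sigma^{1/2}\big)\to0 .$$

*Proof.* Start the flow at $(1-\varepsilon)\omega'+\varepsilon\omega_0$, where $\omega'\in\mathcal A$ has deficit at most $\varepsilon/2$. By (2), Lemma 4 applies. Put
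$$L=1+\log(1+6/\varepsilon),\qquad y=L-\log(1+\sigma)\in[1,L].$$

**Step 1: growth of $\int\log y$.** Let
$$Y=\int\log y,\qquad I=\int\Big(\frac{|\nabla P|^2}y+\frac{|\partial y|^2}{y^2}\Big).$$
Lemma 3 and (4) give
$$Y'\ge I-\sqrt{ID}-C.$$
On the other hand, $\partial_ty=\langle P,\mathfrak d(i\zeta)-\varrho\rangle$. Moving the derivative off $\zeta$ by (4) gives
$$Y'\le C\int\Big(\frac{|\nabla P|}y+\frac{|\partial y|}{y^2}+|\xi|\Big)|\zeta|+C\le C\big(\sqrt{ID}+D+1\big).$$
Together these imply $I\le C(D+1)$, and then $Y'\le C(D+1)$. Hence
$$Y(c\varepsilon)\le Y(0)+C\varepsilon. \tag{6}$$

**Step 2: smoothing $y$.** Solve
$$\Box v=0,\quad v(0)=y(0);\qquad\qquad\Box U=K\sigma,\quad U(0)=0 .$$
Lemma 3 and the maximum principle give
$$1\le v\le L,\qquad0\le U\le1,\qquad v\le y+U,\qquad t|\partial v|^2\le L^2. \tag{7}$$
The last bound comes from $\Box(t|\partial v|^2+v^2)\le0$. By (4),
$$\frac d{dt}\int(U+U^2)\le C-2\int|\partial U|^2+3\int|\partial U||\xi|\le C(1+D).$$
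Thus $\int U\le C\varepsilon$.

Put $z=\log v$. Since $z\le\log y+U$, (6) gives $\int z(c\varepsilon)\le\int z(0)+C\varepsilon$. Also $\Box z=|\partial z|^2$, so
$$\frac d{dt}\int z\ge\frac12\int|\partial z|^2-\frac12D. \tag{8}$$
Integrating (8), we find $t\in[c\varepsilon/2,c\varepsilon]$ with $\int|\partial z|^2\le C$. Fix this $t$.

Since $\log L-\log y\le L-y\le\sigma$, we have $\int(\log L-z(0))\le C$. By (8) also $\int(\log L-z(t))\le C$, and this integrand is nonnegative.

**Step 3: the cutoff.** Fix a smooth $\vartheta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$. Set $\eta=\vartheta(z(t)/\log L)$. Then
$$\int(1-\eta)\le \frac C{\log L},\qquad\int|\partial\eta|^2\le \frac C{(\log L)^2}.$$
On $\operatorname{supp}\eta$, (7) gives $y\ge L^{1/4}-1$. So there
$$\sigma\le C\varepsilon^{-1}e^{-L^{1/4}},\qquad|\partial\eta|\le CL\varepsilon^{-1/2}.$$
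As $L\to\infty$, all three limits hold for $\omega(t)$. They also hold for the uniformly equivalent metric $\hat\omega(t)\in\mathcal A$, which we take as $\omega$. ∎

### 4.4 Improving the deficit

**Lemma 6.** *There are $s_k\to0$ and metrics in $\mathcal A$ that are bounded below by $s_k\omega_0$ and have deficit $o(s_k)$.*

*Proof.* Take $\omega,\eta$ from Lemma 5 and let $\varepsilon\to0$. Choose $s\to0$ such that
$$\varepsilon/s\to0,\qquad s\sup_{\operatorname{supp}\eta}\big(\sigma+|\partial\eta|\sigma^{1/2}\big)\to0 .$$
Fix $\chi=\omega_0+\mathfrak d\gamma\in\mathcal A$, independent of $\varepsilon$, and put
$$a=\mathfrak d(\eta\gamma)=\eta(\chi-\omega_0)+O_\gamma\big(|\partial\eta|\sigma^{1/2}\big).$$
The error term tends to zero in $L^1$. Moreover $s\sup|a|\to0$ and $\int|a|$ is bounded. Thus $\omega+sa\in\mathcal A$, and
$$C\varepsilon\ge E(\omega+sa)-E(\omega)=s\Big(\int\operatorname{tr}_\omega a+o(1)\Big).$$
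It follows that $\int\eta\sigma\ge\int\eta\operatorname{tr}_\omega\chi-o(1)$.

Now $\operatorname{tr}_\omega\chi\ge3+\log(\chi^3/\omega^3)$. Also $\log(\chi^3/\omega^3)\le C_\chi(1+\sigma^{1/2})$, so Cauchy–Schwarz gives $\int(1-\eta)\log(\chi^3/\omega^3)\le o(1)$. Therefore
$$\int\eta\sigma\ge3+E(\chi)-E(\omega)-o(1)\ge3-\delta(\chi)-o(1).$$
Since $\chi$ was arbitrary, $\liminf\int\eta\sigma\ge3$.

As $s\sigma\to0$ uniformly on $\operatorname{supp}\eta$, we get $\int\log(1+s\sigma)\ge(3-o(1))s$. By (2), the metric $(1-s)\omega+s\omega_0$ has deficit $o(s)$. ∎

**Lemma 7.** *There are metrics $\omega_k'$ and $\omega_k\in\mathcal A$ with*
$$D(\omega_k')\to0,\qquad\sup|\omega_k-\omega_k'|_{\omega_k'}\to0,\qquad\delta(\omega_k)\to0 .$$

*Proof.* Start the flow at the metrics of Lemma 6, with $\varepsilon=s_k$. Their deficits are at most $\theta^2\varepsilon$, for some $0<\theta=\theta_k\to0$.

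Let $\phi(t)=\int\operatorname{tr}_{\omega(t)}\varrho$, and let $\Phi(t)$ be its average over $[0,t]$. Both are bounded by Lemma 4, and $t\Phi'=\phi-\Phi$. Since $\int\sigma^2\le C/\varepsilon$,
$$E^*\ge E(\hat\omega(t))\ge E(\omega(t))+t\phi(t)-Ct^2/\varepsilon .$$
Together with (5), this gives, for $t\in[\theta\varepsilon,\theta^{1/2}\varepsilon]$,
$$\frac1t\int_0^tD\,dt'\le C\theta^{1/2}-t\Phi'(t).$$
The average of $-t\Phi'$ over this interval, with respect to $dt/t$, is $O(1/|\log\theta|)$. So there is a time $r\le\theta^{1/2}\varepsilon$ at which $D=o(1)$. Take $\omega_k'=\omega(r)$ and $\omega_k=\hat\omega(r)$. The other two limits follow from Lemma 4. ∎

### 4.5 End of the proof of Proposition 2

Let $f_k$, $\xi_k$, $\Delta$ and pointwise norms refer to $\omega_k'$. By condition 4,
$$\int|\partial f_k|_{\omega_0}\le\Big(\int|\partial f_k|^2\Big)^{1/2}\Big(\int\operatorname{tr}_{\omega_0}\omega_k'\Big)^{1/2}\to0 .$$
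The $L^1$ Poincaré inequality gives
$$f_k\to E^*\quad\text{and}\quad\log(\omega_k^3/\mu)\to E^*\quad\text{in }L^1. \tag{9}$$

**$E^*$ does not depend on $\mu$.** Let $\mu_s=(1-s)\mu_0+s\mu_1$ for $s$ in a neighbourhood of $[0,1]$, and put $H(s)=\int\log(\mu_s/\mu_0)\,\mu_s$. The function
$$F(s)=\sup_{\omega\in\mathcal A}\int\log(\omega^3/\mu_0)\,\mu_s=E^*(\mu_s)+H(s)$$
is convex. Testing $F(s')$ with the sequence (9) for $\mu_s$ gives $F(s')\ge F(s)+(s'-s)H'(s)$. Hence $F'=H'$ almost everywhere, and $F-H$ is constant.

For any $\omega\in\mathcal A$, the choice $\mu=\omega^3/\int\omega^3$ now gives $\int\omega^3\le e^{E^*}$. With (9) and Fatou's lemma, this shows $V=e^{E^*}$. Scheffé's lemma gives (a).

**Proof of (b).** We may assume $0\le u\le B$. For large $k$ we have $\Delta u\ge-4$. Applying (4) to $u^2$ gives
$$\int|\partial u|^2\le4B+B\int|\partial u||\xi_k|,$$
so $\int|\partial u|^2\le C_B$.

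The Lipschitz function $\psi=\min(e^{f_k},V)$ tends to $V$ in $L^1$ and satisfies $|\partial\psi|\le V|\partial f_k|$. By (4),
$$\int\psi\,\Delta u=-\int\langle\partial u,\partial\psi+\psi\xi_k\rangle\to0$$
uniformly in $u$. Since $\omega_k+dd^cu>0$,
$$\int(\omega_k+dd^cu)\wedge\omega_k'^{\,2}\ge\frac13\int\psi\,\big(\operatorname{tr}_{\omega_k'}\omega_k+\Delta u\big)=V-o(1).$$
By Lemma 7, the same lower bound holds with $\omega_k^2$ in place of $\omega_k'^{\,2}$.

Finally, $\int(dd^cu)^3=0$, and $\int\omega_k\wedge(dd^cu)^2=0$ because $\omega_k$ is pluriclosed. Therefore
$$\int(\omega_k+dd^cu)^3=3\int(\omega_k+dd^cu)\wedge\omega_k^2-2\int\omega_k^3. \tag{10}$$
The right side is at least $V-o(1)$, and the left side is at most $V$. ∎

## 5. Construction of a Kähler current

Applying the volume bound to a midpoint gives
$$\int\chi_1^2\wedge\chi_2\le\tfrac83V\qquad(\chi_1,\chi_2\in\mathcal A). \tag{11}$$
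Fix $\mu$ and the sequence $\omega_k$ of Proposition 2. Put $\kappa=1/32$.

**Lemma 8.** *Fix $B\ge1$. For all large $k$ there is a smooth $\eta:X\to[0,1]$ with*
$$\omega_k+B\,dd^c\eta>\kappa\eta\,\omega_0,\qquad\int\eta\,\mu\ge\tfrac12 .$$

*Proof.* Write $\omega=\omega_k$. Take $k$ so large that the volumes in Proposition 2(b) are at least $\frac{11}{12}V$.

Let $\mathcal K=\{\eta\in L^\infty:0\le\eta\le1\}$, with the weak-$*$ topology. Let $\mathcal G$ be the cone of smooth strictly positive $(2,2)$-forms. Define
$$\Lambda(\eta,G)=\int\eta\,\omega^3+\int\big(\omega\wedge G+B\eta\,dd^cG-\kappa\eta\,\omega_0\wedge G\big).$$

**Step 1: $\max_\eta\Lambda(\eta,G)\ge\frac23V$ for every $G$.** Put $\nu=\omega_0\wedge G$. For $N\ge0$ consider the equation
$$\chi^3=\eta\,(\omega^3+N\nu),\qquad\chi=\omega+B\,dd^c\eta>0 .$$
The maximum principle gives $\min\frac{\omega^3}{\omega^3+N\nu}\le\eta\le1$. The linearization of the logarithmic equation is $B\Delta_\chi-\eta^{-1}$, which is invertible. By (MA), the solution $\eta=1$ at $N=0$ continues to all $N\ge0$.

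Let $m=\int\eta\,\nu$. Integrating the equation gives
$$\int\eta\,\omega^3+Nm\ge\tfrac{11}{12}V .$$
If $Nm<V/4$ for all $N$, then $m\to0$ as $N\to\infty$. Since $\Lambda\ge\frac23V-\kappa m$, the claim follows in this case.

Otherwise choose $N$ with $Nm=V/4$. Diagonalizing $\omega_0$ with respect to $\chi$ gives the pointwise inequality
$$(\chi\wedge G)(\chi^2\wedge\omega_0)\ge\tfrac13\,\chi^3\,\nu\ge\tfrac N3(\eta\nu)^2 .$$
By Cauchy–Schwarz and (11),
$$\int\chi\wedge G\ge\frac{Nm^2}{8V}=\kappa m .$$
So again $\Lambda\ge\frac23V$.

**Step 2: a bounded solution.** By minimax, some $\eta\in\mathcal K$ has $\Lambda(\eta,G)\ge\frac23V$ for all $G$. Scaling $G$ to zero and to infinity gives
$$\int\eta\,\omega^3\ge\tfrac23V,\qquad\omega+B\,dd^c\eta\ge\kappa\eta\,\omega_0\quad\text{as currents}.$$
In particular, $\eta$ agrees almost everywhere with a bounded quasi-plurisubharmonic function. By Proposition 2(a), $\int\eta\,\mu>\frac12$ for large $k$.

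**Step 3: smoothing**, as in [BK]. In each chart of a finite cover, the convolution $\eta_r^\alpha$ satisfies
$$\omega+B\,dd^c\eta_r^\alpha\ge\kappa\eta_r^\alpha\omega_0-o(1)\,\omega_0\qquad(r\to0). \tag{12}$$
By (R), these functions differ by $o(1)$ on overlaps. Add to each an $o(1)$ multiple of a fixed cutoff function, so that it is not the largest near the boundary of its chart. Then take the regularized maximum.

The resulting smooth function $\tilde\eta$ is uniformly within $o(1)$ of each $\eta_r^\alpha$. Its complex Hessian dominates a convex combination of the Hessians of the functions being glued. So $\tilde\eta$ satisfies (12), and $\tilde\eta\to\eta$ in $L^1$.

Replace $\eta$ by $(1-\epsilon)(\tilde\eta+\epsilon')$, choosing $\epsilon$, then $\epsilon'$, then $r$ sufficiently small. This function takes values in $[0,1]$, and the gain $\epsilon\omega$ absorbs the errors. ∎

**Lemma 9.** *There are a closed $(1,1)$-current $\Theta$ and a function $q\in\mathcal K$ with*
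$$\Theta\ge\tfrac\kappa3\,q\,\omega_0,\qquad\int\Theta\wedge\omega_0^2\le\tfrac83V,\qquad\int q\,\mu\ge2^{-5}.$$

*Proof.* Take $\omega=\omega_k$ and $\eta$ as in Lemma 8. Define three metrics in $\mathcal A$:
$$\chi_1=\omega+B\,dd^c\eta,$$
$$\chi_2=\omega+\tfrac B2dd^c(\eta^2)=(1-\eta)\omega+\eta\chi_1+B\,i\partial\eta\wedge\bar\partial\eta,$$
$$\chi=\tfrac13(\omega+\chi_1+\chi_2).$$
Then $\chi=\omega+dd^cu$ with $0\le u\le B$. Moreover
$$\kappa\eta\,\omega_0\le3\chi,\qquad\pm B\,dd^c\eta\le3\chi,\qquad B\,i\partial\eta\wedge\bar\partial\eta\le3\chi. \tag{13}$$

Fix a smooth real function $v$ and a smooth $(1,0)$-form $\gamma$. Put
$$a=\mathfrak d(\eta^2\gamma),\qquad b=dd^c(\eta^2v).$$
By (13), $\eta^{p/2}|\alpha|_\chi$ is bounded for every fixed smooth $p$-form $\alpha$. Hence $|a|_\chi$ and $|b|_\chi$ are bounded, and in the norm of $\chi$,
$$a=\eta^2\,\mathfrak d\gamma+O(B^{-1/2}),\qquad b=\eta^2dd^cv+O(B^{-1/2}). \tag{14}$$
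All these bounds are independent of $k$ and $B$.

Thus $\chi+sb+ta\in\mathcal A$ on a fixed square $|s|,|t|\le s_0$. On this square the cubic polynomials
$$p_k(s,t)=\int(\chi+sb+ta)^3$$
satisfy $0<p_k\le V$, so their coefficients are bounded. For fixed $B$, Proposition 2(b) gives $p_k(s,0)\to V$.

Any limit $p$ of the $p_k$ therefore satisfies $p(s,t)\le V=p(s,0)$. This forces $\partial_tp(s,0)=0$ for all $s$, so the coefficient of $st$ in $p$ vanishes. That is,
$$\lim_{k\to\infty}\int\chi\wedge a\wedge b=0. \tag{15}$$

Let $k\to\infty$ and then $B\to\infty$, along subsequences. Let $\Theta$ be the resulting weak limit of $\eta^4\chi$, and let $q$ be the weak-$*$ limit of $\eta^5$. The three inequalities in the lemma follow from (13), (11) and Jensen's inequality. By (14) and (15),
$$\int\Theta\wedge(\bar\partial\gamma+\partial\bar\gamma)\wedge dd^cv=0\qquad\text{for all }\gamma,v .$$

Using both $\gamma$ and $i\gamma$, we obtain $\partial\Theta\wedge dd^cv=0$ for every $v$. Choosing $v$ quadratic in a chart gives $\partial\Theta\wedge dz^j\wedge d\bar z^l=0$ for all $j,l$. For a $(2,1)$-current on a threefold, this means $\partial\Theta=0$. Since $\Theta$ is real, it is closed. ∎

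**End of the proof of Theorem B.** Let $\mathcal Q$ be the set of $q\in\mathcal K$ for which there is a closed current $\Theta\ge\frac\kappa3q\,\omega_0$ with $\int\Theta\wedge\omega_0^2\le\frac83V$. This set is convex, weak-$*$ compact and independent of $\mu$.

By Lemma 9, $\max_{\mathcal Q}\int q\,\mu\ge2^{-5}$ for every smooth positive $\mu$ of mass one. By minimax, a single $q\in\mathcal Q$ satisfies this inequality for all such $\mu$. Hence $q\ge2^{-5}$ almost everywhere.

The corresponding closed current dominates a positive multiple of $\omega_0$. By (K), $X$ is Kähler. ∎
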